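\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lk}{Link}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\HH}{H}
\newcommand{\RH}{\widetilde{\HH}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
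\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\smallskip}

\title[Hurwitz spaces and moments of Artin $L$-functions]{Twisted homology of Hurwitz spaces, with applications to moments of Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the moment conjecture of Conrey--Farmer--Keating--Rubinstein--Snaith, with a power saving, for the Artin $L$-functions of real representations in families of $G$-extensions of $\F_q(t)$. Here $G$ is any finite group generated by a rational conjugacy class, and $q$ is fixed and large in terms of $G$ and the order of the moment. One case is the family of Dedekind zeta functions of degree $d$ fields with squarefree discriminant, for any $d$. The main input is a vanishing theorem for the twisted homology of Hurwitz spaces, which we prove using Putman's method of coefficient systems on simplicial complexes.
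\end{abstract}

\maketitle

\section{Introduction}

The \emph{moments} of a family of $L$-functions are the averages of products of their values on the critical line. Following Keating--Snaith \cite{KS}, Conrey--Farmer--Keating--Rubinstein--Snaith \cite{CFKRS} gave a recipe that predicts them up to a power-saving error. For quadratic extensions of $\F_q(t)$ with $q$ large, the prediction is now a theorem \cite{BDPW,MPPRW}. In this paper we prove it for nonabelian extensions.

\subsection{Families of extensions}
Throughout, $G$ is a nontrivial finite group, $c\subset G$ is a conjugacy class that generates $G$, and $e$ is the order of the elements of $c$. We assume that $c$ is \emph{rational}, that is, closed under powers prime to $e$. Let $q$ be a prime power prime to $|G|$.

Let $\cF_n$ be the set of isomorphism classes of Galois extensions $K/\F_q(t)$, equipped with an identification of the Galois group with $G$ and with a place above $\infty$, such that:
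\begin{itemize}
\item the place $\infty$ splits completely;
\item each nontrivial inertia group is generated by an element of $c$; and
\item the degrees of the ramified places of $\F_q(t)$ add up to $n$.
\end{itemize}
Call a complex representation $\rho$ of $G$ \emph{admissible} if it is irreducible, nontrivial, and defined over $\mathbb R$. Put $\nu_\rho=\rank(\rho(g)-1)$ for $g\in c$. In the variable $x=q^{1/2-s}$, the Artin $L$-function of $\rho$ and $K\in\cF_n$ is a polynomial $\Lambda(x,\rho,K)$ of even degree $d_\rho=n\nu_\rho-2\dim\rho$.

\subsection{The prediction}
A \emph{local type} at a finite place $\fp$ is a pair $(g,\phi)\in(c\cup\{1\})\times G$ with $\phi g\phi^{-1}=g^{|\fp|}$. It records a generator of inertia and a Frobenius element. There are $|G|$ local types with $g=1$ and $|G|$ with $g\in c$. Give each of the former probability $\frac{|\fp|}{(|\fp|+1)|G|}$ and each of the latter probability $\frac{1}{(|\fp|+1)|G|}$.

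Fix admissible $\rho_1,\ldots,\rho_r$, and write $i\sim j$ if $\rho_i\cong\rho_j$. For $x=(x_1,\ldots,x_r)$, set
\[Z(x)=\prod_{i}(1-q^{-1/2}x_i)^{-\dim\rho_i}\ \prod_{\fp\ne\infty}\mathbb E\Big[\prod_{i}\det\big(1-(q^{-1/2}x_i)^{\deg\fp}\phi\ \big|\ \rho_i^{\,g}\big)^{-1}\Big],\]
where $\rho_i^{\,g}$ is the subspace fixed by $g$. We will see that
\[A(x)=Z(x)\prod_{i\le j,\ i\sim j}(1-x_ix_j)\]
is holomorphic for $|x_i|<q^{1/6}$. For $I\subset\{1,\ldots,r\}$, let $x^I$ be obtained from $x$ by inverting the coordinates in $I$. The recipe of \cite{CFKRS} gives the main term
\[M_n(x)=\sum_{I\subset\{1,\ldots,r\}}Z(x^I)\prod_{i\in I}x_i^{d_{\rho_i}}.\]
The poles of the summands on the unit torus cancel.

\subsection{Moments}
Our main result confirms this prediction.

\begin{maintheorem}\label{thm:A}
Given $G$ and $r$, there are $q_0$ and $\delta>0$ with the following property. Let $q\ge q_0$ be prime to $|G|$, and let $\rho_1,\ldots,\rho_r$ be admissible. Then for all $n$ with $\cF_n\neq\emptyset$ and all $x$ with $|x_1|=\cdots=|x_r|=1$,
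\[\frac1{|\cF_n|}\sum_{K\in\cF_n}\prod_{i=1}^r\Lambda(x_i,\rho_i,K)=M_n(x)+O(q^{-\delta n}).\]
The implied constant depends only on $G$, $r$ and $q$.
\end{maintheorem}

When all the $\rho_i$ equal $\rho$, the usual evaluation of the recipe \cite{CFKRS} shows that $M_n(1,\ldots,1)$ is a polynomial in $n$ with leading term
\[A(1,\ldots,1)\prod_{j=1}^r\frac{j!}{(2j)!}\cdot(\nu_\rho n)^{r(r+1)/2}.\]
Each Euler factor of $A(1,\ldots,1)$ is positive, so this is the asymptotic for the $r$th moment of $L(\frac12,\rho,K)$.

\begin{example}
Let $G=S_d$ with $d\ge3$, and let $c$ be the class of transpositions. Up to a constant multiplicity, $\cF_n$ is the set of degree $d$ extensions $F/\F_q(t)$ that are split at $\infty$ and have squarefree discriminant of degree $n$. All nontrivial irreducible representations are admissible. The standard one has $L$-function $\zeta_F(s)/\zeta_{\F_q(t)}(s)$, so Theorem \ref{thm:A} computes the moments of the Dedekind zeta value $\zeta_F(\frac12)$.
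\end{example}

\begin{example}
A class of involutions is rational. Theorem \ref{thm:A} therefore applies to every nonabelian finite simple group, and to the dihedral groups of twice odd order.
\end{example}

Apart from the choice of behavior at $\infty$, the case $G=\Z/2$ is due to Bergstr\"om--Diaconu--Petersen--Westerland \cite{BDPW} and Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW}. An extension to cyclic groups is announced in \cite{DIPP}. For nonabelian $G$, even the asymptotic size of $\cF_n$ is a recent theorem of Landesman--Levy \cite{LL1}, building on Ellenberg--Venkatesh--Westerland \cite{EVW}. See \cite{ES,LL2,Ma} for further counting results. Over $\Q$, Shankar--S\"odergren--Templier \cite{SST} obtained the first moment for $S_3$-cubic fields. We know of no earlier asymptotic for a second or higher moment of a representation of dimension at least $2$ in these families.

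\begin{remark}
As in the quadratic case, $q_0$ depends on $r$. We also do not treat complex or quaternionic $\rho$, for which root numbers enter the prediction.
\end{remark}

\subsection{Twisted homology of Hurwitz spaces}
The set $\cF_n$ consists of the $\F_q$-points of a Hurwitz scheme. Let $\Hur_n$ be its space of complex points. The homology of the universal curve gives a symplectic local system $V_\rho$ of rank $d_\rho$ on $\Hur_n$ for each admissible $\rho$. A partition $\lambda$ with $\ell(\lambda)\le d_\rho/2$ rows determines an irreducible representation of $\Sp(V_\rho)$, and so a local system $V_{\rho,\lambda}$.

\begin{maintheorem}\label{thm:B}
Let $\rho$ be admissible and let $\epsilon>0$. There are $\delta>0$ and $n_0$ such that
\[\HH_k(\Hur_n;V_{\rho,\lambda}\otimes W')=0\]
whenever $n\ge n_0$, $\ell(\lambda)\ge\epsilon n$ and $k\le\delta n$. Here $W'$ is any algebraic representation of the product of the $\Sp(V_{\rho'})$ over the admissible $\rho'\not\cong\rho$.
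\end{maintheorem}

The relevant $\lambda$ have size comparable to $n$, and can be larger than $n$. Stability theorems whose range depends on the polynomial degree of the coefficients say nothing about the large ones.

\subsection{Method}
Putman \cite{Pu} proved twisted stability theorems by spreading the coefficients over a highly connected complex as a nonconstant equivariant coefficient system. A vanishing theorem for that system then plays the role that connectivity plays for constant coefficients. We follow this plan. The vertices of our complex carry orthogonal symplectic subspaces of $V_\rho$. To a simplex we attach the coinvariants of the coefficient module under the symplectic group of the sum of its subspaces. The resulting vanishing theorem (Theorem \ref{thm:vanishing}) has a range that does not depend on the module. As in Putman's theorem on congruence subgroups, the argument ends by showing that a certain group acts trivially on the image of a stabilization map.

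The idea of getting a uniform range by comparing a group with its symplectic image comes from \cite{MPPRW}. That paper needs the image to be arithmetic, and uses Borel's vanishing theorem and the connectivity of complexes attached to the image. We need only Zariski density.

\subsection{Outline}
After the background in \S\ref{sec:complexes}--\S\ref{sec:hurwitz}, we prove the vanishing theorem in \S\ref{sec:vanishing} and turn it into a general machine in \S\ref{sec:machine}. In \S\ref{sec:strings} we build a complex to feed into the machine, and \S\ref{sec:B} proves Theorem \ref{thm:B}. We count extensions with local conditions in \S\ref{sec:local}, and \S\ref{sec:A} proves Theorem \ref{thm:A}.

\section{Background I: complexes and coefficient systems}\label{sec:complexes}

\subsection{Conventions}
We count the empty set as a simplex, and write $|\sigma|$ for the number of vertices of $\sigma$. A complex is \emph{$i$-acyclic} if its reduced integral homology vanishes in degrees at most $i$. For $i=-1$ this means that it has a vertex, and for $i\le-2$ it is no condition.

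A complex $T$ is \emph{ordered} if each simplex has a total order on its vertices, compatibly with passing to faces. Following \cite{Pu}, the \emph{forward link} $T^\sigma$ consists of the simplices of $\Lk_T(\sigma)$ whose vertices come after those of $\sigma$. Thus $T^\emptyset=T$ and $(T^\sigma)^\tau=T^{\sigma\cup\tau}$.

\subsection{Coefficient systems}
A \emph{coefficient system} $\mathcal M$ on $T$ assigns a vector space $\mathcal M(\tau)$ to each simplex, and functorially a map $\mathcal M(\tau)\to\mathcal M(\tau')$ to each face $\tau'\subset\tau$. Its augmented chain complex has terms $\bigoplus_{|\tau|=p}\mathcal M(\tau)$, and its differential is the alternating sum of the face maps. We put this term in degree $p$, one more than the usual degree.

\section{Background II: Hurwitz spaces}\label{sec:hurwitz}

\subsection{Bundles}
In this paper a \emph{surface} $\Sigma$ is a closed disk $D$ with finitely many open disks removed, which we call \emph{holes}. A \emph{bundle with $n$ branch points} on $\Sigma$ is a set $P$ of $n$ interior points together with a principal $G$-bundle over $\Sigma\setminus P$ whose monodromy around each point of $P$ lies in $c$. It is \emph{connected} if its total space is.

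A \emph{frame} at a point is an element of the fiber there. Consider a path from a framed point to a branch point. Its \emph{label} is the monodromy of the loop that follows the path, circles the branch point counterclockwise, and returns.

Fix $b\in\partial D$. Up to homotopy, $\Hur_n$ is the space of connected bundles on $D$ with $n$ branch points, a frame at $b$, and trivial monodromy along $\partial D$. It is a finite cover of the configuration space $\Conf_n(D)$. Each component is thus a $K(\Gamma,1)$, where $\Gamma$ is the stabilizer of a framed bundle in the braid group. We view braids as mapping classes of $(D,P)$. Each element of $\Gamma$ has a unique lift to the bundle that is the identity over $\partial D$.

\subsection{The symplectic representations}\label{sec:Vrho}
A point of $\Hur_n$ determines a closed branched $G$-cover $C$ of the sphere. An admissible $\rho$ has an invariant nondegenerate symmetric form $(\cdot,\cdot)$. We set $V_\rho=(\HH_1(C;\C)\otimes\rho)_G$, with the symplectic form
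\[\langle\alpha\otimes w,\alpha'\otimes w'\rangle=\sum_{y\in G}(\alpha\cdot y\alpha')\,(w,yw').\]
Identify $\Sym^2V_\rho$ with the Lie algebra of $\Sp(V_\rho)$, so that $v^2$ acts by $v'\mapsto\langle v',v\rangle v$.

Let $\gamma\subset D\setminus P$ be a simple closed curve with trivial monodromy, and let $\tilde\gamma$ be a lift. The Dehn twist about $\gamma$ lies in $\Gamma$ and lifts to the product of the twists about the curves $y\tilde\gamma$. By the Picard--Lefschetz formula, it acts on $V_\rho$ as the unipotent element $\exp(\pm N_\gamma)$, where
\begin{equation}\label{eq:twist}
N_\gamma=\sum_i(\tilde\gamma\otimes w_i)^2\qquad\text{for an orthonormal basis $(w_i)$ of $\rho$.}
\end{equation}

\section{Vanishing I: coinvariants on a simplex}\label{sec:vanishing}

From now on, representations of algebraic groups are algebraic, complex and finite-dimensional. If $H'$ is a nondegenerate subspace of a symplectic space $H$, then $\Sp(H')$ is regarded as the subgroup of $\Sp(H)$ that fixes $H'^\perp$.

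\subsection{Traceless tensors}
Let $\omega\in H\otimes H$ be the invariant bivector. Let $H^{[j]}$ be the quotient of $H^{\otimes j}$ by the span of the tensors obtained by inserting $\omega$ in two positions. By Weyl's construction \cite[\S17.3]{FH}, the irreducible representation indexed by $\lambda$ is the image of a Young symmetrizer on $H^{[|\lambda|]}$. The next lemma is a form of the classical theory of Stiefel harmonics (compare \cite{Ge}).

\begin{lemma}\label{lem:stiefel}
Let $H=H'\oplus H''$ be an orthogonal sum of symplectic spaces. The natural map $(H'')^{\otimes j}\to(H^{[j]})^{\Sp(H')}$ is surjective. It is bijective if $\dim H'\ge\dim H''$.
\end{lemma}

\begin{proof}
Write $\omega=\omega'+\omega''$. Since $\Sp(H')$ is reductive, invariants in $H^{[j]}$ lift to $H^{\otimes j}$. By the first fundamental theorem of invariant theory, the invariants there are spanned by the tensors obtained from tensors on $H''$ by inserting copies of $\omega'$. In $H^{[j]}$ we can replace each $\omega'$ by $-\omega''$. This proves surjectivity.

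If $\dim H'\ge\dim H''$, then there is a linear map $H'\to H''$ that takes $\omega'$ to $-\omega''$. Together with the identity of $H''$, it gives a map $H\to H''$ that kills $\omega$. The $j$th tensor power of this map descends to $H^{[j]}$ and is a left inverse.
\end{proof}

Applying a Young symmetrizer to the surjection, we get:
\begin{equation}\label{eq:length}
\text{if $\ell(\lambda)>\dim H''$, the representation indexed by $\lambda$ has no $\Sp(H')$-invariants.}
\end{equation}

\subsection{The vanishing theorem}
Let $\sigma$ be a finite ordered set, and let $H_v$ for $v\in\sigma$ be symplectic spaces of the same dimension. For $J\subset\sigma$, put $H_J=\bigoplus_{v\in J}H_v$ and $\Sp_J=\Sp(H_J)$. For a representation $W$ of $\Sp_\sigma$, let $W_J$ be its $\Sp_J$-coinvariants. Then $\tau\mapsto W_{\sigma\setminus\tau}$ is a coefficient system on the simplex $\sigma$. Let $E(\sigma)$ be its augmented chain complex:
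\[E(\sigma)_p=\bigoplus_{\tau\subset\sigma,\ |\tau|=p}W_{\sigma\setminus\tau}.\]

\begin{theorem}\label{thm:vanishing}
For every $W$, we have $\HH_p(E(\sigma))=0$ if $|\sigma|\ge2p+2$.
\end{theorem}

\begin{proof}
The dual complex has terms $(W^*)^{\Sp_{\sigma\setminus\tau}}$, and its maps are signed inclusions. It is an additive functor of $W^*$, so we may assume that $W^*=H_\sigma^{[j]}$. Only the $\tau$ with $|\tau|\le p+1\le|\sigma|/2$ affect degree $p$. For these, Lemma \ref{lem:stiefel} identifies the term indexed by $\tau$ with
\[H_\tau^{\otimes j}=\bigoplus_{f\colon\{1,\ldots,j\}\to\tau}H_{f(1)}\otimes\cdots\otimes H_{f(j)},\]
compatibly with the inclusions. In degrees at most $p+1$, the dual complex therefore splits as a sum over maps $f$ whose image $\tau_0$ has at most $p+1$ elements. The summand of $f$ is a fixed vector space tensored with the cochain complex of the cube $\{\tau\mid\tau_0\subset\tau\subset\sigma\}$. That complex is exact because $\tau_0\ne\sigma$.
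\end{proof}

\section{Vanishing II: the machine}\label{sec:machine}

\subsection{Setup}
Fix a real number $a\ge5$, an even integer $h>0$, and a linear algebraic group $\bL$. The only role of $\bL$ is to carry the factor $W'$ in Theorem \ref{thm:B}.

\begin{definition}\label{def:system}
A \emph{system of height $N$} consists of a group $\Gamma$, a homomorphism $\Gamma\to\Sp(V)\times\bL$, an order-preserving action of $\Gamma$ on an ordered complex $T$, and an $h$-dimensional nondegenerate subspace $H_v\subset V$ for each vertex $v$. We require the following for every simplex $\sigma$ of $T$ and every simplex $\tau$ of $T^\sigma$.
\begin{itemize}
\item[(a)] We have $\gamma H_v=H_{\gamma v}$ for $\gamma\in\Gamma$. The stabilizer $\Gamma_v$ acts trivially on $H_v$, and $H_v\perp H_w$ if $\{v,w\}$ is an edge.
\item[(b)] The link of $\tau$ in $T^\sigma$ is $i$-acyclic whenever $|\sigma|+|\tau|+a(i+2)\le N$.
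\item[(c)] The image in $\Sp(V)\times\bL$ of the centralizer of $\Gamma_{\sigma\cup\tau}$ in $\Gamma_\sigma$ has Zariski closure containing $\Sp_\tau\times1$.
\end{itemize}
\end{definition}

For each simplex $\sigma$, the group $\Gamma_\sigma$ acting on $T^\sigma$ and on $H_\sigma^\perp$ is a system of height $N-|\sigma|$.

Call a representation of $\Sp(V)\times\bL$ \emph{$t$-large} if it has no nonzero $\Sp(H)$-invariants for any nondegenerate $H\subset V$ with $\dim H\ge th$. This property passes to direct sums, to subquotients, and to restrictions to $\Sp(H_\sigma^\perp)\times\bL$.

\subsection{The machine}

\begin{theorem}\label{thm:machine}
Consider a system of height $N$ and a $t$-large representation $W$. Then $\HH_k(\Gamma;W)=0$ whenever $t+a(k+1)\le N$.
\end{theorem}

\begin{proof}
We argue by induction on $k$, for all systems and all $W$ at once. There is nothing to prove for $k<0$.

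Define a chain complex $Q$ of $\Gamma$-modules by
\[Q_p=\bigoplus_{J\subset\sigma,\ |\sigma\setminus J|=p}W_J,\]
where $\sigma$ ranges over the simplices of $T$. Write $w[J,\sigma]$ for the image of $w\in W$ in the summand indexed by $J\subset\sigma$. If $\sigma\setminus J=\{v_1<\cdots<v_p\}$, set
\[\partial\big(w[J,\sigma]\big)=\sum_{i=1}^p(-1)^i\big(w[J\cup v_i,\sigma]-w[J,\sigma\setminus v_i]\big).\]
The pairs $J\subset\sigma$ index the cells of the cubical cone on $T$, and $Q$ is its chain complex with coefficients in the system $J\mapsto W_J$. Let $F_j\subset Q$ be the subcomplex where $|\sigma|\le j$. Then $F_0$ is $W$ in degree $0$, and $F_j/F_{j-1}=\bigoplus_{|\sigma|=j}E(\sigma)$. We write $\bH$ for hyperhomology.

\step{1}{We have $\bH_k(\Gamma;Q)=0$.}

Filter $Q$ by the subcomplexes where $|J|\ge j$. The associated graded complex is the sum over $J$ of the augmented chain complexes of $\Lk_T(J)$ with constant coefficients $W_J$. If $|J|\ge t$, then $W_J=0$. If $|J|<t$, then $\Lk_T(J)$ is $(k-1)$-acyclic by (b). Hence $\HH_p(Q)=0$ for $p\le k$, and the claim follows.

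\step{2}{We have $\bH_k(\Gamma;F_3)=0$.}

By Step 1, it suffices to show that $\bH_{k+1}(\Gamma;Q/F_3)=0$. By Shapiro's lemma, this will follow if
\[\HH_{k+1-p}\big(\Gamma_\sigma;\HH_p(E(\sigma))\big)=0\qquad\text{for all $p$ and all $\sigma$ with $|\sigma|\ge4$.}\]
By Theorem \ref{thm:vanishing}, we may assume that $|\sigma|\le2p+1$. Then $p\ge2$ and $|\sigma|\le a(p-1)$, so $t+a(k+2-p)\le N-|\sigma|$. Moreover, $\HH_p(E(\sigma))$ is a $t$-large representation of $\Sp(H_\sigma^\perp)\times\bL$, since it is a subquotient of a sum of copies of $W$. As $k+1-p<k$, the inductive hypothesis applies.

\step{3}{The map $\HH_k(\Gamma;W)\to\bH_k(\Gamma;F_3)$ is injective.}

The terms of $F_3$ are sums of modules induced from $\Gamma_\sigma$-modules $W_J$ with $|\sigma|\le3$. Since $3\le a$, their homology vanishes below degree $k$ by induction. It follows that
\begin{equation}\label{eq:coker}
\bH_k(\Gamma;F_3)=\operatorname{coker}\Big(\HH_k(\Gamma;(F_3)_1)\xrightarrow{\ \partial\ }\HH_k(\Gamma;(F_3)_0)\Big).
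\end{equation}
Let $\pi_\sigma\colon W\to W$ be the $\Sp_\sigma$-equivariant projection onto the $\Sp_\sigma$-invariants. The formula $\pi(w[\sigma,\sigma])=\pi_\sigma w$ defines a $\Gamma$-map $\pi\colon(F_3)_0\to W$ that is the identity on $F_0$. By \eqref{eq:coker}, it suffices to show that $\pi\partial$ induces zero on $\HH_k$.

Identify the summand of $(F_3)_1$ indexed by $J\subset\sigma$ with $W^{\Sp_J}$. On it, $\pi\partial$ is the restriction of $\pm(\pi_\sigma-1)$. So we must show that the composite
\begin{equation}\label{eq:composite}
\HH_k(\Gamma_\sigma;W)\xrightarrow{\ f_*\ }\HH_k(\Gamma_\sigma;W)\longrightarrow\HH_k(\Gamma;W)
\end{equation}
is zero for the $\Gamma_\sigma$-endomorphism $f=\pi_\sigma-1$ of $W$.

Let $R\subset\operatorname{End}(W)$ be the span of the operators $z-1$ with $z\in\Gamma$ centralizing $\Gamma_\sigma$. Inner automorphisms act trivially on $\HH_k(\Gamma;W)$, so \eqref{eq:composite} vanishes for $f\in R$. The condition $y-1\in R$ is Zariski closed in $y$, so by (c) it holds for all $y\in\Sp_\sigma$. Averaging over a maximal compact subgroup of $\Sp_\sigma$ gives $\pi_\sigma-1\in R$.

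Steps 2 and 3 together prove the theorem.
\end{proof}

\section{The complex of strings}\label{sec:strings}

In this section we fix a bundle with $n$ branch points on a surface $\Sigma$. We also fix a finite nonempty set of \emph{base points} on the outer boundary, each with a frame.

\subsection{Arcs that preserve the monodromy}
The vertices of the \emph{arc complex} $\mathcal A$ are the isotopy classes of embedded arcs from a base point to a branch point whose interiors avoid $P$. A simplex is a collection of arcs that can be made disjoint except at the base points. In particular, they end at distinct branch points. Hatcher--Wahl \cite[Proposition 7.2]{HW} proved that $\mathcal A$ is $(n-2)$-connected.

Cutting along a simplex $\sigma$ gives a surface $\Sigma_\sigma$ with $n-|\sigma|$ branch points. The base points split into several copies, which inherit frames, and the link of $\sigma$ is the arc complex of $\Sigma_\sigma$. Let $M(\sigma)\subset G$ be the monodromy group of the bundle over $\Sigma_\sigma$. Let $Y(\Sigma)\subset\mathcal A$ be the subcomplex of those $\sigma$ with $|M(\sigma)|=|M(\emptyset)|$.

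\begin{lemma}\label{lem:Y}
The complex $Y(\Sigma)$ is $(n-1-|M(\emptyset)|)$-acyclic.
\end{lemma}

\begin{proof}
We adapt the standard argument for nonseparating curve systems, using induction on $|M(\emptyset)|$. Call $v\in\sigma$ \emph{essential} if $M(\sigma\setminus v)$ is larger than $M(\sigma)$, and let $\ess(\sigma)$ be the set of essential vertices.

Given $\sigma$, compute monodromy at a framed point off $\sigma$. For $v\in\sigma$, let $g_v$ be the monodromy of a loop around the end of $v$ that meets $\sigma$ only in one point of $v$. For each face $\tau\subset\sigma$,
\[M(\tau)=\langle M(\sigma),\ g_v\mid v\in\sigma\setminus\tau\rangle\qquad\text{and}\qquad\ess(\tau)=\{v\in\tau\mid g_v\notin M(\tau)\}.\]
Hence $\ess(\tau)\subset\ess(\sigma)$. Also, $\kappa=\ess(\sigma)$ satisfies $M(\kappa)=M(\sigma)$ and $\ess(\kappa)=\kappa$. Conversely, if $\ess(\kappa)=\kappa$ and $\tau$ is a simplex of $Y(\Sigma_\kappa)$, then $\ess(\kappa\cup\tau)=\kappa$.

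Filter the augmented chain complex of $\mathcal A$ by $|\ess(\sigma)|$. The bottom term is that of $Y(\Sigma)$. The other graded pieces are sums of the augmented chain complexes of the $Y(\Sigma_\kappa)$, shifted up by $|\kappa|$, where $\kappa=\ess(\kappa)\ne\emptyset$. For these we have $|M(\kappa)|<|M(\emptyset)|$, so by induction they have no homology in degrees at most $n-|M(\emptyset)|$. The same is then true of the pair $(\mathcal A,Y(\Sigma))$. Since $\mathcal A$ is $(n-2)$-connected, the lemma follows.
\end{proof}

\subsection{Strings}
A word $u$ in the alphabet $c$ is \emph{balanced} if it is a nonempty concatenation of runs, each consisting of $e$ copies of a single letter. Let $u$ be balanced of length $m$.

A \emph{$u$-string} is an embedded path that starts at a base point, passes through exactly $m$ branch points, and ends at the last of them, such that their labels, read along the left side of the path, spell $u$. The monodromy around a $u$-string is trivial.

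Assume that the bundle is connected. The vertices of the \emph{complex of strings} $T_u(\Sigma)$ are the isotopy classes of $u$-strings off which the bundle stays connected. A simplex is a collection of strings that can be made disjoint except at the base points, and off whose union the bundle stays connected. As with arcs, the link of $\sigma$ is $T_u(\Sigma_\sigma)$.

\begin{theorem}\label{thm:strings}
Let $a=m|c|+|G|+2$. If $n\ge a(i+2)$, then $T_u(\Sigma)$ is $i$-acyclic.
\end{theorem}

The constant $a$ does not depend on the holes or on the base points.

\begin{proof}
We use induction on $i$, for all surfaces and connected bundles at once. The case $i\le-2$ is empty. Let $i\ge-1$, and fix an interval $I$ in the outer boundary that contains no base point.

\step{1}{If $n\ge a(i+1)+|G|+2$, then $\RH_i(T_u(\Sigma))$ is generated by the images of the groups $\RH_i(T_u(\Sigma_v))$. Here $v$ ranges over the arcs from $I$ to a branch point off which the bundle stays connected.}

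Pick $b'\in I$. Let $T^+$ be the complex whose simplices are disjoint collections of $u$-strings and of arcs from $b'$ to branch points, off whose union the bundle stays connected.

First filter its augmented chain complex by the number $p$ of strings. The graded pieces are sums of the augmented chain complexes of $Y(\Sigma_\sigma)$, taken with the single base point $b'$ and shifted up by $p=|\sigma|$. By Lemma \ref{lem:Y}, these have no homology in degrees at most $p+n-mp-1-|G|$. This number is at least $i$ when $p\le i+1$, and larger $p$ do not contribute in degrees at most $i$. So $T^+$ is $i$-acyclic.

Now filter by the number $p$ of arcs. The graded pieces come from the complexes $T_u(\Sigma_\tau)$, shifted up by $p=|\tau|$. For $p\ge2$ we have $n-p\ge a(i+3-p)$, so $\RH_{i+1-p}(T_u(\Sigma_\tau))=0$ by induction. Hence $\bigoplus_v\RH_i(T_u(\Sigma_v))$ surjects onto $\HH_{i+1}(T^+,T_u(\Sigma))$, which surjects onto $\RH_i(T_u(\Sigma))$.

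\step{2}{If $n\ge a(i+2)$, then $\RH_i(T_u(\Sigma))$ is generated by cycles that avoid $m/e$ disks with trivial boundary monodromy.}

We can apply Step 1 a total of $m|c|$ times. So it is enough to consider a cycle $z$ whose strings avoid $m|c|$ disjoint arcs starting on $I$, where the bundle is connected off the union of these arcs and any simplex of $z$.

Trivialize the bundle over $I$. Some $m$ of the arcs have the same label. Divide them into consecutive groups of $e$, and thicken each group to a disk. This gives disjoint disks $O_1,\ldots,O_{m/e}$ that avoid the strings of $z$. Each contains $e$ branch points with equal labels, and has trivial boundary monodromy.

Replacing the bundle over each $O_j$ by a trivial one gives a bundle $\mathcal P_0$ with $n-m$ branch points. It is connected off each simplex of $z$. The original bundle is recovered by implanting the disks $O_j$ in $\mathcal P_0$, each along a chosen sheet.

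\step{3}{Such a cycle $z$ is a boundary.}

Realize the finitely many strings of $z$ in general position, so that strings spanning a simplex are disjoint. Keep them fixed and drag one of the disks $O_j$ along a path. The dragging identifies the complexes of strings for the different positions of $O_j$. Whenever $O_j$ is off the strings, they define a cycle.

We claim that its homology class does not change when $O_j$ crosses a string $\alpha$. The crossing replaces $\alpha$ by a string $\alpha'$ that passes on the other side of $O_j$. This is again a $u$-string, since $\partial O_j$ has trivial monodromy. Write $z=\alpha*l+z'$, where $l$ is an $(i-1)$-cycle and $z'$ does not involve $\alpha$. The crossing changes $z$ by $(\alpha'-\alpha)*l$. The cycle $l$ lies in the complex of strings of the surface obtained by removing $\alpha$, $\alpha'$ and the disk between them. That complex is contained in the links of both $\alpha$ and $\alpha'$. It is $(i-1)$-acyclic by induction, because $n-m-e\ge a(i+1)$. So $l$ bounds in it, and the claim follows.

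Since $\mathcal P_0$ is connected, we can drag $O_j$ to any position and any sheet. This conjugates its labels by an arbitrary element of $G$, a device that goes back to Conway--Parker (see the appendix of \cite{FV}). Line the disks up next to a base point, in a collar that avoids the strings of $z$. As $c$ is a single conjugacy class, we can arrange that their labels spell $u$. A path through them is then a $u$-string $\beta$ disjoint from all the strings of $z$. It spans a simplex with each simplex of $z$, since $\mathcal P_0$ is connected off that simplex. So the cone with apex $\beta$ fills our cycle.
\end{proof}

\section{Vanishing for Hurwitz spaces}\label{sec:B}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $\epsilon<1$. Let $\Gamma$ be the fundamental group of a component of $\Hur_n$. Put $V=V_\rho$ and $\nu=\nu_\rho$, and let $\bL$ be the product of the other $\Sp(V_{\rho'})$.

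Let $u_0$ be a balanced word with one run for each element of $c$. Fix $g\in c$ and an even integer $s\ge4$, to be chosen later. Let $u$ consist of $2es$ copies of $g$ followed by $u_0$, so that $m=e(2s+|c|)$. Let $T=T_u(D)$, with the single base point $b$. Order the strings of a simplex from left to right at $b$. The forward link $T^\sigma$ is the complex of strings of $D_\sigma$, based at the rightmost copy of $b$.

We will make $T$ into a system of height $N=n/m$, with $a$ as in Theorem \ref{thm:strings}. That theorem gives condition (b) of Definition \ref{def:system}.

\step{1}{We construct subspaces $H_v$ of dimension $h=2e(s-2)\nu$ that satisfy (a).}

Divide the first $2es$ branch points of a string $v$ into two \emph{segments} of $es$ consecutive points. Consider one segment. For $1\le i\le es-e+1$, let $\gamma_i$ be the boundary of a thin disk along $v$ that contains its points $i,\ldots,i+e-1$. The curve $\gamma_i$ has trivial monodromy. Let $U\subset V$ be the sum of the subspaces $\tilde\gamma_i\otimes\rho$.

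The curves $\gamma_i$ and $\gamma_j$ are disjoint for $j\ge i+e$. The curves $\gamma_i$ and $\gamma_{i+e-1}$ meet twice and bound a bigon around one branch point. For suitable lifts, the pairing between them is thus $(w,w')\mapsto\pm(w,(1-g^{\pm1})w')$, which has rank $\nu$. So the matrix of pairings of $\tilde\gamma_i\otimes\rho$ with $\tilde\gamma_{j+e-1}\otimes\rho$, for $1\le i,j\le es-2e+2$, is block triangular with diagonal blocks of rank $\nu$. It follows that $U$ contains a nondegenerate subspace of dimension $e(s-2)\nu$.

Choose such a subspace for each of the two segments, call these the \emph{pieces} of $v$, and let $H_v$ be their sum. An element of $\Gamma_v$ can be taken to be the identity near $\partial D\cup v$. Its lift is then the identity over that set, so it fixes $H_v$ pointwise. We can therefore make the choices for one vertex in each orbit and translate them. Distinct pieces of a simplex come from disjoint curves, so they are orthogonal.

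\step{2}{Condition (c) holds.}

Let $\tau$ be a nonempty simplex of $T^\sigma$, and let the disk $D'$ be a regular neighborhood of $\tau$ in $D_\sigma$. Twists about curves in $D'$ with trivial monodromy lie in $\Gamma_\sigma$ and commute with $\Gamma_{\sigma\cup\tau}$. Let $\fg\subset\bigoplus_{\rho'}\Sym^2V_{\rho'}$ be the Lie algebra of the Zariski closure of the group they generate, where $\rho'$ runs over all admissible representations. It contains the logarithms $N_\gamma$ of the twists, whose components are given by \eqref{eq:twist}.

Let $\gamma$ and $\gamma'$ be curves from Step 1 that belong to different segments of $\tau$. The bundle over $D'$ stays connected off the disks they bound, because $u$ ends with $u_0$. Join $\gamma$ to $\gamma'$ by an embedded arc in $D'$. By dragging the disk bounded by $\gamma'$ around a loop, we can arrange that a lift of the arc joins $\tilde\gamma$ to $y^{-1}\tilde\gamma'$, for any given $y\in G$. The band sum $\gamma''$ along this arc has trivial monodromy, and has a lift homologous to $\tilde\gamma+y^{-1}\tilde\gamma'$. So $\fg$ contains $\frac12(N_{\gamma''}-N_\gamma-N_{\gamma'})$, whose $\rho'$-component is
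\[\sum_i(\tilde\gamma\otimes w_i)\cdot\big(\tilde\gamma'\otimes\rho'(y)w_i\big).\]
By linearity, we may replace $y$ by any element of $\C[G]$. Choose one that acts by a prescribed endomorphism on $\rho$ and by zero on the other $\rho'$. We find that $\fg$ contains the subspace $(\tilde\gamma\otimes\rho)\cdot(\tilde\gamma'\otimes\rho)$ of $\Sym^2V$.

Thus $\fg\supset H\cdot H'$ for any two distinct pieces $H,H'$ of $\tau$. For $\xi\in H$ and $\eta,\eta'\in H'$ with $\langle\eta,\eta'\rangle\ne0$, the bracket $[\xi\eta,\xi\eta']$ is a nonzero multiple of $\xi^2$. So $\fg$ also contains each $\Sym^2H$, and hence all of $\Sym^2H_\tau$. Since $\Sp_\tau$ is connected, (c) follows.

\step{3}{We apply the machine.}

We have $h=m\nu-e(|c|+4)\nu$. Choose $s$ so large that $h/m\ge\nu-\epsilon/3$, and put $t=\lceil(1-\frac{\epsilon}{3\nu})\frac nm\rceil$. Since $\dim V\le n\nu$,
\[\dim V-th\le\tfrac23\epsilon n<\ell(\lambda).\]
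By \eqref{eq:length}, the representation $V_{\rho,\lambda}\otimes W'$ is $t$-large. Theorem \ref{thm:machine} shows that its homology vanishes in degree $k$ as long as $a(k+1)\le\frac{\epsilon n}{3\nu m}-1$. The numbers $a$ and $m$ do not depend on $n$, so the theorem follows.
\end{proof}

\section{Hurwitz spaces with local conditions}\label{sec:local}

Theorem \ref{thm:B} will dispose of the large partitions. For the small ones, we must count extensions with prescribed behavior at a set of places whose total degree grows linearly with $n$.

\subsection{Topology}
Let $\Sigma$ be a surface. For each hole $o$, fix a point on its boundary and an element $g_o\in c\cup\{1\}$. Let $\cH_n(\Sigma)$ be the space of connected bundles with $n$ branch points, framed at $b$ and at the chosen points, whose monodromy around each hole $o$ is $g_o$ in the frame there. There is no condition on the outer boundary.

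Let $\widetilde G$ be the group with generators $[g]$ for $g\in c$ and relations $[g][g'][g]^{-1}=[gg'g^{-1}]$. It is graded by $\deg[g]=1$. Choose disjoint arcs from $b$ to the branch points and the holes, and multiply their nontrivial labels in order. The resulting element $\mu\in\widetilde G$ does not depend on the arcs. Let $\cH_n(\Sigma)^\mu$ be the locus where it takes a given value. We only consider $\mu$ of the correct degree, namely $n$ plus the number of holes with $g_o\neq1$.

We use the following theorem of Landesman--Levy. The stable calculation behind it is in \cite{RW}.

\begin{theorem}[\cite{LL1}]\label{thm:LL}
Fix $k$. For all sufficiently large $n$, each component of $\cH_n(D)$ maps to $\Conf_n(D)$ by an isomorphism on $\HH_k(-;\Q)$.
\end{theorem}

Versions for other surfaces appear in \cite{LL2}. We need a range that is uniform in the number of holes, so we give a proof.

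\begin{proposition}\label{prop:holes}
There is $a_0\geq1$, depending only on $G$ and $c$, such that for $n\ge a_0(k+2)$ the map $\cH_n(\Sigma)^\mu\to\Conf_n(\Sigma)$ is an isomorphism on $\HH_k(-;\Q)$, for all $\Sigma$ and $\mu$.
\end{proposition}

\begin{proof}
Let $u_0$ be the word from \S\ref{sec:B}. Let $m$ be its length, let $a$ be its constant in Theorem \ref{thm:strings}, and put $a_0=3a$. The product $z\in\widetilde G$ of the letters of $u_0$ is central. Adding a $u_0$-string at $b$ gives a stabilization map $\cH_{n-m}(\Sigma)^{\mu z^{-1}}\to\cH_n(\Sigma)^\mu$.

\step{1}{This map is an isomorphism on $\HH_k$ for $n\ge a_0(k+2)$.}

This is Quillen's argument. The space of bundles equipped with a $p$-dimensional simplex of $T_{u_0}(\Sigma)$ is homotopy equivalent to $\cH_{n-m(p+1)}(\Sigma)$. Theorem \ref{thm:strings} therefore gives a spectral sequence with
\[E^1_{p,j}=\HH_j(\cH_{n-m(p+1)}(\Sigma))\quad(p\ge-1),\qquad E^\infty_{p,j}=0\quad(p+j\le k).\]
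Strings have trivial total monodromy, so the braid that exchanges two adjacent ones preserves the framed bundle. All the face maps are thus homotopic to the stabilization map. Hence $d^1\colon E^1_{p,j}\to E^1_{p-1,j}$ is the stabilization map for even $p$ and zero for odd $p$. By induction on $k$, and because $a_0\ge3m$, we get $E^2_{p,j}=0$ for $j<k$ and $p+j\le k+1$. So $E^2_{-1,k}=E^2_{0,k}=0$, which is the claim.

Likewise, $\HH_k(\Conf_n(\Sigma))$ is stable for $n\ge2k$ \cite{Se}. It therefore suffices to prove the proposition in the colimit under stabilization. Stabilized bundles are connected, so allowing disconnected bundles does not change the colimit, and we do allow them. We use induction on the number of holes.

\step{2}{The colimit statement holds for $\Sigma=D$.}

The components of the spaces of framed bundles on $D$ form a monoid with generators $[g]$ and relations $[g][g']=[gg'g^{-1}][g]$. In it, $z$ is central and divisible by each generator, so inverting $z$ gives $\widetilde G$. For each $\mu$, the colimit thus has exactly one component. Now apply Theorem \ref{thm:LL}.

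\step{3}{The colimit statement holds in general.}

Join the outer boundary to the marked point of a hole by an arc $\alpha$, and let $\Sigma'$ be the result of cutting along $\alpha$. Filter by the open sets where at most $p$ branch points lie on $\alpha$. In the resulting spectral sequence, $E^1_{p,j}$ is the $j$th homology of the locus with exactly $p$ points on $\alpha$. The differential $d^1$ is the alternating sum, over these points, of the difference between pushing the point off to the left and to the right. There is a compatible spectral sequence for $\Conf_n(\Sigma)$, and both commute with stabilization.

Read the labels $g_1,\ldots,g_p$ and the frame at the hole along one side of $\alpha$. This splits the locus into pieces indexed by $c^p\times G$. Each piece is equivalent to a space of bundles on $\Sigma'$ whose invariant in $\widetilde G$ is determined by $\mu$ and the index. By induction, in the colimit
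\[E^1_{p,j}=R_p\otimes\HH_j(\Conf_\infty(\Sigma');\Q),\qquad R_p=\Q[c]^{\otimes p}\otimes\Q[G].\]
On configuration spaces, all the pushing maps are homotopic to the stabilization map, which is invertible in the colimit. On indices, pushing the $i$th point one way deletes $g_i$. Pushing it the other way deletes $g_i$ and also acts by $g_i$ on the later entries, if we read along the appropriate side. Here $G$ acts on $c$ by conjugation and on itself by translation. So, up to sign, $d^1$ is given by the differential
\[\partial(g\otimes y)=gy-y-g\otimes\partial y\qquad(g\in c,\ y\in R_{p-1})\]
on $R_\bullet$. For $\Conf_\infty(\Sigma)$, the complex $R_\bullet$ is replaced by $\Q$ in each degree, with zero differential. It remains to show that the augmentation $\HH_p(R_\bullet)\to\Q$ is an isomorphism.

We use an argument of Etingof--Gra\~na \cite{EG}. The formula for $\partial$ shows that each $g\in c$ acts trivially on $\HH_*(R_\bullet)$, so all of $G$ does. We may thus pass to $G$-coinvariants, where the term $gy-y$ disappears. This gives $\HH_0(R_\bullet)=\Q$ and
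\[\HH_p(R_\bullet)\cong\big(\Q[c]\otimes\HH_{p-1}(R_\bullet)\big)_G\cong\HH_{p-1}(R_\bullet)\qquad(p\ge1).\]
So $\HH_p(R_\bullet)$ is one-dimensional. The sum of all basis vectors of $R_p$ is a cycle with nonzero augmentation, which completes the proof.
\end{proof}

\subsection{Passing to finite fields}\label{sec:etale}
We recall some standard facts. There is a Hurwitz scheme $\mathsf H_n$ over $\Z[1/|G|]$, finite \'etale over $\Conf_n(\A^1)$, with $\mathsf H_n(\C)=\Hur_n$ and $\mathsf H_n(\F_q)=\cF_n$. It carries a universal smooth projective $G$-cover of $\mathbb P^1$. See \cite[\S7]{EVW} and \cite[\S11]{LWZ}.

Fix a prime $\ell\nmid q$ and an isomorphism $\overline\Q_\ell\cong\C$. Take the $\rho$-part of the first cohomology of the universal cover, with a half Tate twist. It is a lisse symplectic sheaf, pure of weight $0$, which gives $V_\rho$ over $\C$. Its Frobenius class $\Theta_{\rho,K}$ at $K\in\cF_n$ satisfies $\Lambda(x,\rho,K)=\det(1-x\Theta_{\rho,K})$.

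Now let $S\subset\A^1_{\F_q}$ be a reduced divisor. Let $X\to\Conf_{n}(\A^1\setminus S)$ be finite \'etale of degree $N$, and let $\cV$ be a lisse sheaf on $X$ that is pure of weight $0$. Suppose that over $\overline\F_q$ these lift to the Witt vectors $W(\overline\F_q)$, which we embed in $\C$. Then:
\begin{itemize}
\item[(i)] $\HH_c^{2n-k}(X_{\overline\F_q},\cV)\cong\HH_k(X(\C);\cV)$, and the components of $X_{\overline\F_q}$ correspond naturally to those of $X(\C)$.
\item[(ii)] The total dimension of these groups is at most $2^{2n+\deg S}N\rank\cV$.
\item[(iii)] The Frobenius eigenvalues on $\HH_c^{2n-k}$ have absolute value at most $q^{n-k/2}$.
\end{itemize}
Statement (i) is Poincar\'e duality together with the usual comparison theorem, as in \cite[Proposition 7.7]{EVW}. The comparison applies because the ordered configuration space has a relative normal crossings compactification, along whose boundary all these sheaves are tame by Abhyankar's lemma. For (ii), cut the plane along disjoint rays from the points of $S$ and use the Fox--Neuwirth cells of the complement. This divides $\Conf_n(\C\setminus S)$ into at most $\binom{n+\deg S}{n}2^n$ open cells. Statement (iii) is Deligne's theorem \cite{De}.

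\subsection{Counting}
From here on, $C$ denotes a constant that depends only on $G$ and $r$ and may change from line to line. Implied constants may also depend on $q$. Put $\eta=1/(4a_0)$.

\begin{proposition}\label{prop:count}
Let $q$ be large in terms of $G$, let $n$ be large, and assume that $\cF_n\ne\emptyset$. Then $|\cF_n|\gg q^n$. Let $S$ be a set of finite places of total degree at most $n/2$, and fix a conjugacy class of local types at each. The proportion of $K\in\cF_n$ with these local types is the product of their probabilities, up to an error $O(C^nq^{-\eta n})$.
\end{proposition}

\begin{proof}
Choose representatives $(g_\fp,\phi_\fp)$, and let $n'=n-\sum_{g_\fp\ne1}\deg\fp$. Then $n'\ge n/2$. Consider the locus in $\mathsf H_n$ of covers that are branched at $\fp\in S$ exactly when $g_\fp\ne1$. It is finite \'etale over $\Conf_{n'}(\A^1\setminus S)$.

For a geometric point $o$ of $S$, pull the universal cover back along $z\mapsto o+z^e$, normalize, and take the fiber at $z=0$. By Abhyankar's lemma, this is a $G$-torsor with a commuting action of $\mu_e$. Over the residue field of $\fp$, such objects are equivalent to $G$-torsors over the completion at $\fp$ whose ramification index divides $e$. Let $X$ be the finite \'etale $\F_q$-scheme over our locus that parametrizes isomorphisms, along $S$, of these objects with the ones given by the $(g_\fp,\phi_\fp)$. Then $|X(\F_q)|$ is the number of $K$ with the given local types, multiplied by the product of the orders of the centralizers $Z_G(g_\fp,\phi_\fp)$.

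The same construction works over $W(\overline\F_q)$ after lifting the points of $S$. Up to homotopy, $X(\C)$ is the union of the $\cH_{n'}(\Sigma)^\mu$, where $\Sigma$ has $\deg S$ holes and $\mu$ runs over the elements of degree $n$ with trivial image in $G$. By Proposition \ref{prop:holes} with $k=0$, the map $X\to\mathsf H_n$ is a bijection on geometric components. Let $b_n$ be the number of components fixed by Frobenius. Then $b_n\ge1$ because $\cF_n\ne\emptyset$.

For each fixed component, pullback from $\Conf_{n'}(\A^1\setminus S)$ is a Frobenius-equivariant injection on $\HH_c^{2n'-k}$. By (i) and Proposition \ref{prop:holes}, it is an isomorphism for $k\le n'/a_0-2$. The trace formula, with (ii) and (iii), now gives
\[|X(\F_q)|=b_n\,|\Conf_{n'}(\A^1\setminus S)(\F_q)|+O(C^nq^{n-\eta n}).\]
The count on the right is the coefficient of $y^{n'}$ in
\[\frac{1-qy^2}{1-qy}\prod_{\fp\in S}(1+y^{\deg\fp})^{-1}.\]
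Moving the contour to $|y|=1/2$ shows that it is
\[q^{n'}(1-q^{-1})\prod_{\fp\in S}(1+|\fp|^{-1})^{-1}+O(C^n).\]
The case $S=\emptyset$ gives $|\cF_n|=b_nq^n(1-q^{-1})+O(C^nq^{n-\eta n})$. Dividing, we find that the proportion is
\[\prod_{\fp\in S}\frac{|\fp|^{\,[g_\fp=1]}}{(|\fp|+1)\,|Z_G(g_\fp,\phi_\fp)|}+O(C^nq^{-\eta n}),\]
where $[g_\fp=1]$ is $1$ if $g_\fp=1$ and $0$ otherwise. Each factor is the probability of the corresponding conjugacy class.
\end{proof}

\section{Moments of Artin $L$-functions}\label{sec:A}

We expand the product of $L$-functions into irreducible characters and treat large and small partitions separately, as in \cite{Sa,BDPW}.

\subsection{The Euler product}

\begin{lemma}\label{lem:euler}
The function $A(x)$ is holomorphic for $|x_i|<q^{1/6}$.
\end{lemma}

\begin{proof}
Fix $\theta<1/6$ and let $|x_i|\le q^\theta$. Put $y_i=(q^{-1/2}x_i)^{\deg\fp}$. The average over $G$ of the character of $\rho_i$ is $0$, and that of $\Sym^2\rho_i$ is $1$. That of $\rho_i\otimes\rho_j$ is $1$ if $i\sim j$ and $0$ otherwise. The ramified types have total probability less than $|\fp|^{-1}$. The Euler factor of $Z$ at $\fp$ is therefore
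\[\prod_{i\le j,\ i\sim j}(1-y_iy_j)^{-1}\cdot\Big(1+O\big(|\fp|^{3\theta-3/2}+|\fp|^{\theta-3/2}\big)\Big).\]
The product over $\fp$ of the second factors converges uniformly. The product of the first factors is $\prod(1-x_ix_j)^{-1}$.
\end{proof}

\subsection{Symplectic characters}
Let $\Theta\in\Sp_{2N}(\C)$, and let $\lambda'$ denote the transpose of a partition $\lambda$. The dual Cauchy identity for symplectic groups (see \cite{BG}) is
\[\prod_{i=1}^j\det(1-x_i\Theta)=(x_1\cdots x_j)^N\sum_{\lambda\subset(j^N)}(-1)^{|\lambda|}\chi_\lambda(\Theta)\,\chi^{\Sp_{2j}}_{(N-\lambda'_j,\ldots,N-\lambda'_1)}(x_1^{\pm1},\ldots,x_j^{\pm1}).\]
Applying the Weyl character formula for $\Sp_{2j}$ to the right side gives the following.

\begin{lemma}\label{lem:coeff}
Let $0\le a_1,\ldots,a_j<N+j$. The coefficient of $x_1^{a_1}\cdots x_j^{a_j}$ in
\[\prod_{i\le i'}(1-x_ix_{i'})\prod_{i<i'}(x_i-x_{i'})\prod_i\det(1-x_i\Theta)\]
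is zero if two of the $a_i$ agree. Otherwise it is $\pm\chi_\lambda(\Theta)$ for a partition $\lambda\subset(j^N)$ with $\ell(\lambda)=\max_ia_i-j+1$. The sign and $\lambda$ do not depend on $\Theta$.
\end{lemma}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put
\[\Delta(x)=\prod_{i\le j,\ i\sim j}(1-x_ix_j)\prod_{i<j,\ i\sim j}(x_i-x_j),\qquad F(x)=\frac{\Delta(x)}{|\cF_n|}\sum_{K\in\cF_n}\prod_i\Lambda(x_i,\rho_i,K),\]
and $\Phi=\Delta Z$. By Lemma \ref{lem:euler}, $\Phi$ is holomorphic for $|x_i|<q^{1/6}$.

Let $r_i$ be the number of $j$ with $j\sim i$, and let $D_i=d_{\rho_i}+2r_i$. Define commuting involutions by $(\iota_if)(x)=x_i^{D_i}f(x^{\{i\}})$. A direct check gives $x_i^{2r_i}\Delta(x^{\{i\}})=-\Delta(x)$. Since the $\Theta_{\rho,K}$ are symplectic, it follows that $\iota_iF=-F$. Let $F_{\rm low}$ be the sum of the terms of $F$ in the monomials $x^{\mathbf a}$ with $a_i<D_i/2$ for all $i$. Then
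\begin{equation}\label{eq:reflect}
F=\prod_i(1-\iota_i)\,F_{\rm low}\qquad\text{and}\qquad\Delta M_n=\prod_i(1-\iota_i)\,\Phi.
\end{equation}
The function $\Delta M_n$ is holomorphic near the unit torus. It changes sign under each $\iota_i$ and under each transposition of variables with $i\sim j$. So it vanishes wherever $\Delta$ does. As $\Delta$ has no repeated factors, $M_n$ is holomorphic near the unit torus. In particular, we may assume that $n$ is large.

We now compare the coefficients of $F_{\rm low}$ and $\Phi$. Write $|\mathbf a|=\sum a_i$.

\step{1}{For $|\mathbf a|\le\eta n$, the coefficients of $x^{\mathbf a}$ in $F_{\rm low}$ and $\Phi$ differ by $O(C^nq^{-\eta n/2})$.}

Since $\eta\le1/4$, these coefficients are the same for $F_{\rm low}$ as for $F$. It is enough to compare the coefficients before multiplying by $\Delta$. The coefficient of $x^{\mathbf a}$ in $\prod_i\Lambda(x_i,\rho_i,K)$ is $q^{-|\mathbf a|/2}$ times a sum over the $O(q^{|\mathbf a|})$ tuples of effective divisors on $\mathbb P^1$ of degrees $a_1,\ldots,a_r$. Each summand is a product of Dirichlet coefficients. It has absolute value at most $|G|^{|\mathbf a|}$, and it depends only on the local types of $K$ at the finite places in the support of the divisors. These places have total degree at most $|\mathbf a|$, and there are at most $(2|G|)^{|\mathbf a|}$ choices of local types there.

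By Proposition \ref{prop:count}, the average of each summand is its expectation under independent random local types, up to $O(C^nq^{-\eta n})$. The expectations give the coefficient of $Z$. The errors add up to $O(C^nq^{|\mathbf a|/2-\eta n})$, as required.

\step{2}{There is $\delta_1>0$, depending only on $G$ and $r$, such that for $|\mathbf a|>\eta n$ the coefficient of $x^{\mathbf a}$ in $F_{\rm low}$ is $O(C^nq^{-\delta_1n/2})$.}

Apply Lemma \ref{lem:coeff} to each isomorphism class among the $\rho_i$. The coefficient is either zero or, up to sign, the average over $\cF_n$ of the trace of Frobenius on a sheaf $\cV=\bigotimes_\rho V_{\rho,\lambda_\rho}$. This sheaf is a summand of the tensor product of the exterior algebras of the $V_{\rho_i}$, so it has rank at most $C^n$.

Some $a_i$ exceeds $\eta n/r$, so one of the $\lambda_\rho$ has $\ell(\lambda_\rho)\ge\eta n/(2r)$. Theorem \ref{thm:B} with $\epsilon=\eta/(2r)$ gives $\delta_1>0$ such that $\HH_k(\Hur_n;\cV)=0$ for $k\le\delta_1n$. By the trace formula and (i)--(iii) of \S\ref{sec:etale}, the sum of the traces has absolute value at most $C^nq^{n-\delta_1n/2}$. Now divide by $|\cF_n|\gg q^n$.

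\step{3}{We divide by $\Delta$.}

The polynomial $F_{\rm low}$ has $O(n^r)$ terms, each of degree $O(n)$. By Cauchy's estimate, the coefficient of $x^{\mathbf a}$ in $\Phi$ is $O(q^{-|\mathbf a|/8})$. Put $\delta=\min(\eta,\delta_1)/20$. Choose $q_0$ so that Proposition \ref{prop:count} applies and $C\le q_0^{\delta}$. Steps 1 and 2 then give
\[F_{\rm low}(x)-\Phi(x)=O(q^{-2\delta n})\qquad\text{for }|x_i|\le\exp(r/n).\]
By \eqref{eq:reflect}, the same bound holds for $F-\Delta M_n$ on the product of the annuli
\[\exp(-i/n)\le|x_i|\le\exp(i/n)\qquad(1\le i\le r).\]
When every $x_i$ is on the boundary of its annulus, each factor of $\Delta$ has absolute value $\gg1/n$. So $F/\Delta-M_n=O(n^{r^2}q^{-2\delta n})$ there. This function is holomorphic on the product of the annuli. By the maximum principle in each variable, the bound also holds on the unit torus, and the theorem follows.
\end{proof}

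\end{document}
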